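\documentclass[a4paper,11pt]{article}

\usepackage{fullpage}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{float}
\usepackage{enumitem}

\newcommand{\exc}[1]{\mathit{excess}(#1)}
\newcommand{\M}{\mathcal{M}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{invariant}[theorem]{Invariant}

\floatstyle{ruled}
\newfloat{algorithm}{H}{loa}
\floatname{algorithm}{Algorithm}

\newlist{lines}{enumerate}{3}
\setlist[lines]{nolistsep,label*=\arabic*.}

\title{Multiple-source multiple-sink maximum flow in planar graphs\\ in $O(n \log n)$ time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We give a deterministic algorithm that finds a maximum flow from a set of sources to a set of sinks in a directed planar graph with $n$ vertices and real capacities in $O(n \log n)$ time and $O(n)$ space. The best previous time bound was $O(n \log^3 n / (\log\log n)^2)$. The new bound matches the best one known for a single source and a single sink. The algorithm cuts every edge in two and then glues the halves back, leaving as little imbalance as possible at each joint.
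\end{abstract}

\section{Introduction}

In the \emph{multiple-source multiple-sink maximum flow} problem we are given a directed graph with capacities on its arcs, a set of sources and a set of sinks, and we want to ship as much flow as possible from the first set to the second. In a general graph one may assume that there is a single source and a single sink, by adding a super-source and a super-sink \cite{FF62}.

Our subject is the case of a \emph{planar} graph with $n$ vertices. For one source and one sink, Borradaile and Klein \cite{BK09} solved it in $O(n \log n)$ time, which is still the best bound for directed planar graphs. Their algorithm does not apply to many sources and sinks, because the two added vertices may destroy planarity. The general version is the one needed for maximum matching in bipartite planar graphs and for minimizing energy functions on a grid of pixels \cite{GPS89,BKMNW17}.

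The study of this version began with Miller and Naor \cite{MN95}, who treated terminals that lie on few faces and terminals with prescribed demands. Borradaile and Wulff-Nilsen \cite{BW10} and Klein and Mozes \cite{KM10} obtained $O(n^{3/2} \log n)$ time for many sources and one sink. Nussbaum \cite{N10} solved the unrestricted problem in $O(n^{3/2} \log^2 n)$ time, and Mozes \cite{M10} removed a logarithmic factor. Borradaile, Klein, Mozes, Nussbaum and Wulff-Nilsen \cite{BKMNW17} then reached $O(n \log^3 n)$ time, using the implementation of Dijkstra's algorithm by Fakcharoenphol and Rao \cite{FR06}. Gawrychowski and Karczmarz \cite{GK18} accelerated that implementation. The resulting bound, $O(n \log^3 n / (\log\log n)^2)$, is to our knowledge the best to date.

The special case of prescribed demands reduces to shortest paths with negative lengths in the dual graph \cite{MN95}. Mozes and Wulff-Nilsen \cite{MW10} solved that problem in $O(n \log^2 n / \log\log n)$ time. Very recently Najar and Zabokritskiy \cite{NZ26} solved it in $O(n \log n)$ time and $O(n \log n)$ space. In the maximum flow problem the demands are unknown, and finding them is the additional difficulty.

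Here we solve the multiple-source multiple-sink problem in $O(n \log n)$ time and $O(n)$ space. The algorithm is deterministic, and the only operations that it applies to capacities are additions, subtractions and comparisons, each counted as one step. In particular it finds a maximum matching in a bipartite planar graph in $O(n \log n)$ time.

The algorithm has three parts. A greedy rule for gluing half-edges decides where flow is left unbalanced (Section~\ref{sec:glue}). A table of a piece with $N$ loose half-edges lets us apply this rule in $O(N)$ amortized time (Section~\ref{sec:table}). Finally, there is an order of gluing in which every piece is a disc and the total work is $O(n \log n)$ (Section~\ref{sec:ears}).

Each part builds on earlier ideas. Balancing separator vertices one by one, while excluding certain residual paths, comes from \cite{JV82,N10,BKMNW17}, and our Invariant~\ref{inv:max} is modeled on the invariant of \cite{N10}. The description of planar flows by potentials is due to Hassin \cite{H81} and to Miller and Naor \cite{MN95}, and tables of boundary distances with the Monge property are from \cite{FR06}. Das, Probst Gutenberg and Wulff-Nilsen \cite{DPW22} store a row of such a table as intervals, each labeled by the last update that improved it, at a polylogarithmic cost per row and update. We keep such intervals in a stack, as is customary in convex dynamic programming \cite{GG89}. The closest result to Section~\ref{sec:table} is that of \cite{NZ26}, where two distance tables are merged in time quadratic in the boundary size, plus the size of the piece. We do not claim quadratic merging of distance tables as new. We give our own procedure because in our setting each new length is chosen during the merge, as a function of the current table. Section~\ref{sec:ears} uses breadth-first levels and fundamental cycles as in \cite{LT79,M86}, and alternates between two weight functions as in \cite{FR06,BKMNW17}.

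\section{Preliminaries}

Let $G = (V,E)$ be a simple connected directed plane graph with $n \geq 2$ vertices, let $S$ and $T$ be disjoint sets of \emph{sources} and \emph{sinks}, and let every arc $e$ have a finite capacity $c(e) \geq 0$. We assume that the reverse of every arc is present, possibly with capacity $0$. The two opposite arcs form an \emph{edge}.

A \emph{pseudoflow} is a real function $f$ on the arcs with $f(u,v) \leq c(u,v)$ and $f(u,v) = -f(v,u)$. The \emph{excess} of a vertex is $\exc{v} = \sum_u f(u,v)$. A \emph{flow} is a pseudoflow with zero excess outside $S \cup T$, and its \emph{value} is the total excess of the sinks. An arc is \emph{residual} if $f(e) < c(e)$ and \emph{saturated} otherwise. A flow is maximum if no path of residual arcs leads from $S$ to $T$ \cite{FF62}. A pseudoflow is \emph{acyclic} if its arcs with positive flow contain no directed cycle. Given a pseudoflow in a planar graph, an acyclic pseudoflow with the same excesses can be found in linear time \cite{KN11}.

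We may assume that every vertex meets at most three edges. Indeed, replace a vertex of degree $d > 3$ by a path of $d$ vertices and attach its edges to them in their cyclic order. Give the arcs of the path, in both directions, capacity $\M$, the sum of all capacities. If the vertex was a source or a sink, one vertex of the path takes this role. The new graph is planar, has $O(n)$ vertices, and has the same minimum cut value. Contracting the paths therefore turns a maximum flow in it into a maximum flow in $G$. From now on $G$ and $n$ refer to the new graph.

We use two standard facts on \emph{difference constraints}. View a constraint $\pi_j - \pi_i \leq w$ as an arc of length $w$ from $i$ to $j$, and suppose that the system is solvable and its graph is strongly connected. First, the maximum of $\pi_j - \pi_i$ over all solutions is the distance $D(i,j)$, and the system is equivalent to the constraints $\pi_j - \pi_i \leq D(i,j)$. Second, suppose that values $\pi_i$, for $i$ in a nonempty set $I$, satisfy those of the latter constraints that have $i,j \in I$. Then, by the triangle inequality,
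\begin{equation} \label{eq:extend}
    \pi_j = \min_{i \in I} \, (\pi_i + D(i,j))
\end{equation}
extends them to a solution.

\subsection{Regions and ears}

Let $H$ be the dual of $G$. It is connected, and may have loops and parallel edges. We identify each edge with its dual, and each vertex of $G$ with a face of $H$. Such a face has at most three sides. We call it a \emph{triangle}, and call the vertices of $H$ on it its \emph{corners}. Any two corners of a triangle are equal or adjacent. If $Z$ and $V \setminus Z$ are nonempty and both induce connected subgraphs of $G$, then the edges between them form a simple cycle of $H$ that separates the triangles of $Z$ from the others.

Let $K$ be a connected subgraph of $H$. A \emph{region} is a face of $K$. A region $R$ is an open disc bounded by one closed walk, which we traverse with $R$ on the left. An edge with $R$ on both sides occurs twice in this walk. The \emph{perimeter} $|\partial R|$ is the length of the walk, and $n_R$ is the number of triangles in $R$. The region is \emph{finished} if no edge of $H$ lies inside it, in which case it is a single triangle.

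An \emph{ear} is a simple path or simple cycle of $H$, with $k \geq 1$ edges and none of them in $K$, that starts at a vertex of $K$ and has no other vertex in $K$ except possibly its last one. An ear runs inside one region $R$, and its \emph{cost} is $(|\partial R| + 2k)^2$. If its last vertex is not in $K$, the ear is \emph{pendant}, and adding it to $K$ leaves $R$ in one part. Adding any other ear splits $R$ into two regions.

\section{Gluing} \label{sec:glue}

We cut every edge $\{u,v\}$ of $G$ in the middle. This replaces it by two half-edges $\{u,p\}$ and $\{v,q\}$, where $p$ and $q$ are new vertices that we call \emph{ports}. These two ports are \emph{mates}. The capacities are $c(u,p) = c(q,v) = c(u,v)$ and $c(v,q) = c(p,u) = c(v,u)$. The graph falls apart into \emph{stars}, one for each vertex of $G$. If we identify every port with its mate we obtain $\hat{G}$, the graph $G$ with every edge subdivided once.

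A \emph{piece} is a network obtained from a set of stars by identifying some pairs of mates. Identified ports are no longer called ports. A piece comes with a linear order $p_1, \dots, p_N$ of its ports, and with a prescribed excess $b(v)$ for each of its other vertices. A \emph{routing} of the piece is a pseudoflow with $\exc{v} = b(v)$ at all these other vertices. The \emph{profile} of the routing is the vector $x$ with $x_i = \exc{p_i}$. The profiles of a piece form a polytope, and all have the same sum $\sigma = -\sum_v b(v)$.

The initial pieces are the stars. For the center $v$ of a star we set
\[
    b(v) = -\sum_i c(v,p_i) \ \text{ if } v \in S, \qquad
    b(v) = \sum_i c(p_i,v) \ \text{ if } v \in T, \qquad
    b(v) = 0 \ \text{ otherwise.}
\]
We build larger pieces by three operations.
\begin{itemize}
    \item \emph{Rotate} shifts the order of the ports cyclically.
    \item \emph{Join} takes the disjoint union of two pieces and concatenates their orders.
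    \item \emph{Glue} applies when $p_1$ and $p_N$ are mates. The values of $x_1 + x_N$ over all profiles form a closed interval. Let $\eta$ be the point of this interval that is closest to $0$. We identify $p_1$ and $p_N$ into a \emph{joint} $m$, and set $b(m) = \eta$.
\end{itemize}
The routings of the glued piece are exactly the routings of the old piece that have $x_1 + x_N = \eta$. Let $S'$ consist of the sources and the joints with $b(m) > 0$, and let $T'$ consist of the sinks and the joints with $b(m) < 0$.

\begin{invariant} \label{inv:max}
    Every piece has a routing. No routing of a piece has a residual path from $S'$ to $T'$, from $S'$ to a port, or from a port to $T'$.
\end{invariant}

\begin{lemma}
    The stars satisfy Invariant~\ref{inv:max}, and the three operations preserve it.
\end{lemma}
\begin{proof}
    The star of a source has a unique routing, which saturates all arcs that leave the source. The star of a sink is symmetric. Any other star has the zero routing and contains no vertex of $S' \cup T'$. Rotating and joining clearly preserve the invariant.

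    After gluing, a routing exists by the choice of $\eta$. Let $f$ be any routing of the new piece, and regard it also as a routing of the old one. Suppose that a simple residual path $Q$ violates the invariant. Then $Q$ contains $m$, as otherwise it violates the invariant in the old piece. If $Q$ starts at a vertex of $S' \setminus \{m\}$, its prefix up to $m$ is a residual path from $S'$ to a port of the old piece, which is impossible. Likewise $Q$ cannot end in $T' \setminus \{m\}$.

    Two cases remain. In the first, $\eta > 0$ and $Q$ leads from $m$ to a port. Here $\eta$ is the minimum of $x_1 + x_N$. In the old piece, $Q$ leads from $p_1$ or $p_N$ to a port different from both. Pushing a small amount of flow along $Q$ gives a routing with $x_1 + x_N < \eta$, a contradiction. In the second case, $\eta < 0$ and $Q$ leads from a port to $m$. Here $\eta$ is the maximum of $x_1 + x_N$, and pushing flow along $Q$ would exceed it.
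\end{proof}

When all mates have been glued, we have the single piece $\hat{G}$. We get rid of the excesses at its joints in the usual way \cite{JV82,N10}.

\begin{lemma} \label{lem:convert}
    Given a routing of the final piece $\hat{G}$, we can find a maximum flow in $G$ in $O(n)$ time.
\end{lemma}
\begin{proof}
    Make the routing acyclic. The excesses do not change, so it is still a routing. Let $A$ be the set of vertices reachable from $S'$ by residual paths. By Invariant~\ref{inv:max}, $A$ is disjoint from $T'$. All arcs that leave $A$ are saturated, so no arc that enters $A$ carries positive flow.

    Every vertex of $A \setminus S$ has nonnegative excess. Visit these vertices in reverse topological order, and at each one decrease the positive flows on incoming arcs until its excess is $0$. This affects only edges inside $A$, and passes the excess to sources or to vertices not yet visited. Symmetrically, every vertex outside $A \cup T$ has nonpositive excess. Visit these in topological order and decrease their positive outgoing flows, which affects only edges outside $A$. The result is a flow that saturates all arcs leaving $A$, so it is maximum. The two halves of each edge now carry the same flow, so this is a maximum flow in $G$.
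\end{proof}

\section{The algorithm} \label{sec:alg}

We need an efficient implementation of the operations and a good order in which to apply them. These are given by the following two lemmas, which we prove in Sections~\ref{sec:table} and~\ref{sec:ears}.

To \emph{lift} a profile through an operation means to find a corresponding profile of the piece, or the two pieces, that existed before it. For a rotation we shift the profile back, and for a join we cut it in two. For a gluing we must add values $x_1$ and $x_N$ with $x_1 + x_N = \eta$ so as to obtain a profile of the old piece.

\begin{lemma} \label{lem:table}
    Every piece can be represented by a table of $(N+1)^2$ numbers, where $N$ is the number of its ports, so that the following holds. The table of a star is computed in $O(1)$ time. A rotation, a join, or any run of consecutive gluings of one piece takes $O(N^2)$ time and space, where $N$ is the number of ports involved at the start. A run of gluings writes a \emph{record} of size $O(N^2)$, with which any profile can be lifted through the whole run in $O(N^2)$ time.
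\end{lemma}

\begin{lemma} \label{lem:ears}
    In $O(n \log n)$ time and $O(n)$ space we can find a sequence of ears that builds $H$ from a single vertex. The sequence is divided into $O(\log n)$ rounds with the following properties.
    \begin{enumerate}[label=(\roman*),nolistsep]
        \item The ears of each round have total cost $O(n)$, and the squared perimeters of the regions after each round sum to $O(n)$.
        \item After round $2k$, every unfinished region has at most $n/2^k$ triangles.
        \item If $R$ is a region after an even round, the later ears in $R$ have total cost $O(n_R \log n + |\partial R|^2)$.
    \end{enumerate}
\end{lemma}

Each step of the boundary walk of a region $R$ runs along a side of a triangle of $R$, and so corresponds to a port of the star of this triangle. The two directions $e$ and $\bar{e}$ of an edge correspond to mates. A piece \emph{represents} $R$ if it consists of the stars of the triangles of $R$, its identified mates are those of the edges inside $R$, and its ports are listed in the order of the boundary walk, starting anywhere.

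We begin with $K = H$, whose regions are represented by the stars, and remove the ears in reverse order. Let $e_1, \dots, e_k$ be the current ear, and let $R$ be the region into which it was added. If the ear is pendant, we rotate the piece that contains it to the order
\[
    \bar{e}_k, \dots, \bar{e}_1, \; W, \; e_1, \dots, e_k ,
\]
where $W$ is the boundary walk of $R$. Otherwise the ear split $R$ into two regions. We rotate their pieces to the orders $\bar{e}_k, \dots, \bar{e}_1, W_1$ and $W_2, e_1, \dots, e_k$ and join them. This gives the order above with $W = W_1 W_2$, which is again the boundary walk of $R$. In both cases, $k$ consecutive gluings produce a piece that represents $R$.

\begin{algorithm}
  \begin{lines}
    \item Compute the sequence of ears of Lemma~\ref{lem:ears}.
    \item Create the star of every vertex of $G$.
    \item For every ear, in reverse order, do:
    \begin{lines}
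        \item Rotate, and join if needed, so that the ports of the ear are at the two ends of one piece.
        \item Glue once for each edge of the ear.
    \end{lines}
    \item Lift the empty profile of $\hat{G}$ through all the operations, down to the stars.
    \item Convert the resulting routing to a maximum flow by Lemma~\ref{lem:convert}, and return it.
  \end{lines}
  \caption{\@} \label{alg:main}
\end{algorithm}

The profile of a star specifies the flow on its half-edges. In Step~4, the values given to two mates add up to the prescribed excess of their joint. Hence the profiles of the stars together form a routing of $\hat{G}$, and the algorithm is correct. Removing an ear involves $|\partial R| + 2k$ ports, so by Lemma~\ref{lem:table} the time spent on it in Steps~3 and~4 is proportional to its cost. Thus each round takes $O(n)$ time and space, and the total time is $O(n \log n)$.

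Keeping the records of all rounds would take $O(n \log n)$ space. We reduce this by recomputation, noting that a repeated computation yields the same values. Let $\rho = 2\lceil \log_2 \log_2 n \rceil$. By Lemma~\ref{lem:ears}, the piece of any one region that exists after round $\rho$ can be built in $O(n)$ space, including its records. We build these pieces one at a time and save only their final tables, whose total size is $O(n)$. Next, for $j = 1, \dots, \rho$, we start from the saved tables, remove the ears of rounds $\rho, \rho - 1, \dots, j$, keep only the records of round $j$, and lift the profiles through that round. This takes $O(n \rho^2) = O(n \log n)$ time and $O(n)$ space, and gives a profile for each saved table. Finally we rebuild these pieces one at a time, now with their records, and lift their profiles to the stars. We have obtained our main result.

\begin{theorem}
    A maximum flow from a set of sources to a set of sinks in a directed planar graph with $n$ vertices and nonnegative real capacities can be computed deterministically in $O(n \log n)$ time and $O(n)$ space.
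\end{theorem}

The flow is integral when the capacities are. To find a maximum matching in a bipartite planar graph within the same bounds, direct all edges from left to right, attach a new source to each left vertex and a new sink to each right vertex, and give all these arcs capacity $1$.

\section{A run of gluings in quadratic time} \label{sec:table}

In this section we prove Lemma~\ref{lem:table}. Consider a piece with $N$ ports. A vector $\pi = (\pi_0, \dots, \pi_N)$ is \emph{realizable} if the differences $x_i = \pi_i - \pi_{i-1}$ form a profile. The \emph{table} of the piece is
\[
    D(i,j) = \max \{ \pi_j - \pi_i \mid \pi \text{ is realizable} \}, \qquad 0 \leq i,j \leq N .
\]
In particular $D(0,N) = \sigma = -D(N,0)$. For a set $J \subseteq \{1, \dots, N\}$, let $\overline{J}$ be its complement, let $x(J) = \sum_{j \in J} x_j$, and let $F(J)$ be the maximum of $x(J)$ over all profiles. Writing $(i,j] = \{i+1, \dots, j\}$, for $i \leq j$ we have
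\begin{equation} \label{eq:DF}
    D(i,j) = F\bigl((i,j]\bigr), \qquad D(j,i) = F\bigl(\overline{(i,j]}\bigr) - \sigma .
\end{equation}

\begin{lemma} \label{lem:describe}
    In every piece built by the three operations, $\pi$ is realizable if and only if $\pi_j - \pi_i \leq D(i,j)$ for all $i,j$. The table of a star is computed in $O(1)$ time, and the table after a rotation or a join in $O(N^2)$ time.

    For a gluing, let $\ell = 1$ and $r = N-1$, and index the new table $D'$ by $\ell, \dots, r$. Then $\eta = \sigma - \sigma'$, where $\sigma'$ is the point of $[-D(r,\ell), D(\ell,r)]$ closest to $\sigma$, and
    \begin{equation} \label{eq:update}
        D'(i,j) = \min \{ D(i,j), \; D(i,\ell) + \sigma' + D(r,j), \; D(i,r) - \sigma' + D(\ell,j) \} .
    \end{equation}
    Given $\sigma$ and the column $D(\cdot,0)$, a profile can be lifted through the gluing in $O(N)$ time.
\end{lemma}
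\begin{proof}
    We use induction on the operations. For the first claim it is enough to describe the realizable vectors by some system of difference constraints. For a star with center $v$ these are $-c(p_i,v) \leq \pi_i - \pi_{i-1} \leq c(v,p_i)$ and $\pi_N - \pi_0 = \sigma$, a system of constant size.

    By \eqref{eq:DF}, the constraints of the table say that the sum of $x$ is $\sigma$ and that $x(J) \leq F(J)$ for every cyclic interval $J$. This description is unaffected by a rotation, and each entry of the rotated table is an old entry plus $0$ or $\pm\sigma$.

    For a join, number the indices of the two tables $D_1$ and $D_2$ by $0, \dots, k$ and $k, \dots, N$. The new system is the union of two systems that share only the variable $\pi_k$. Thus $D(i,j) = D_1(i,k) + D_2(k,j)$ and $D(j,i) = D_2(j,k) + D_1(k,i)$ for $i \leq k \leq j$, and the other entries are inherited.

    For a gluing, we have $x_1 + x_N = \sigma - (\pi_r - \pi_\ell)$, and $\pi_r - \pi_\ell$ ranges over $[-D(r,\ell), D(\ell,r)]$. This gives the value of $\eta$. A vector $(\pi_\ell, \dots, \pi_r)$ is realizable in the new piece if and only if $\pi_r - \pi_\ell = \sigma'$ and the vector extends to a realizable vector of the old piece. By \eqref{eq:extend}, it extends if and only if it satisfies the constraints of $D$ on $\ell, \dots, r$. In that case we can take
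    \[
        \pi_0 = \min_{\ell \leq i \leq r} (\pi_i + D(i,0)), \qquad \pi_N = \pi_0 + \sigma ,
    \]
    which is the required lifting. The new system therefore consists of the constraints of $D$ on $\ell, \dots, r$, an arc of length $\sigma'$ from $\ell$ to $r$, and an arc of length $-\sigma'$ from $r$ to $\ell$. It is solvable, so distances are attained by simple paths. A simple path uses at most one of the two new arcs, and \eqref{eq:update} follows.
\end{proof}

Evaluating \eqref{eq:update} entry by entry would take $\Theta(N^2)$ time for a single gluing. To do better we show that the entries that change form two staircases. This is a consequence of the submodularity of cuts.

\begin{lemma} \label{lem:sub}
    $F(I \cap J) + F(I \cup J) \leq F(I) + F(J)$ for all $I, J \subseteq \{1, \dots, N\}$.
\end{lemma}
\begin{proof}
    For a set $Z$ of vertices of the piece, let $c(Z)$ be the total capacity of the arcs that leave $Z$, and let $b(Z)$ be the sum of $b$ over the vertices of $Z$ that are not ports. Say that $Z$ \emph{fits} $J$ if its ports are exactly the $p_i$ with $i \notin J$. The net flow that a routing sends out of such a set is $x(J) - \sigma - b(Z)$, so $x(J) \leq \sigma + b(Z) + c(Z)$.

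    Take a routing that maximizes $x(J)$, and let $Z$ be the set of vertices reachable by residual paths from the ports outside $J$. By maximality $Z$ fits $J$, and the arcs that leave $Z$ are saturated. Hence $F(J)$ is the minimum of $\sigma + b(Z) + c(Z)$ over the sets that fit $J$. If $Z_1$ fits $I$ and $Z_2$ fits $J$, then $Z_1 \cup Z_2$ fits $I \cap J$ and $Z_1 \cap Z_2$ fits $I \cup J$. The claim follows since $b$ is additive and $c(Z_1 \cup Z_2) + c(Z_1 \cap Z_2) \leq c(Z_1) + c(Z_2)$.
\end{proof}

We consider the entries with $i \leq j$, the \emph{upper half} of the table. Reversing all arcs and negating $b$ negates all profiles, transposes $D$, and negates $\sigma$ and $\sigma'$. So everything below applies equally to the upper half of the transposed table, with $-\sigma'$ in place of $\sigma'$. For a gluing, put
\[
    a_i = D(i,\ell) + \sigma', \qquad w_j = D(r,j),
\]
and call an entry $(i,j)$, with $\ell \leq i \leq j \leq r$, \emph{improved} if $a_i + w_j < D(i,j)$.

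\begin{lemma} \label{lem:stair}
    For $\ell \leq i \leq j \leq r$ we have $D'(i,j) = \min\{D(i,j), a_i + w_j\}$. No diagonal entry is improved. If $(i,j)$ is improved, then so is every $(i',j')$ with $\ell \leq i' \leq i$ and $j \leq j' \leq r$.
\end{lemma}
\begin{proof}
    We apply Lemma~\ref{lem:sub} three times, translating by \eqref{eq:DF}. The sets $(\ell,j]$ and $(i,r]$ give
    \[
        D(\ell,j) + D(i,r) \geq D(i,j) + D(\ell,r) \geq D(i,j) + \sigma' .
    \]
    So the third term of \eqref{eq:update} is at least the first, which proves the formula. No diagonal entry is improved because $D'(i,i) = 0 = D(i,i)$.

    The sets $(i,j']$ and $\overline{(j,r]}$ have intersection $(i,j]$ and union $\overline{(j',r]}$. Therefore
    \[
        D(i,j) - D(r,j) \leq D(i,j') - D(r,j') .
    \]
    The sets $(i',j]$ and $\overline{(\ell,i]}$ have intersection $(i,j]$ and union $\overline{(\ell,i']}$. Therefore
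    \[
        D(i,j) - D(i,\ell) \leq D(i',j) - D(i',\ell) .
    \]
    Thus, within the upper half, $D(i,j) - a_i - w_j$ cannot decrease when $j$ increases or $i$ decreases.
\end{proof}

We can now carry out a run of gluings. We keep the original indices throughout the run, so each gluing increases $\ell$ by one and decreases $r$ by one. We store the upper half of $D$, and separately that of its transpose, as follows. Each row is a stack of \emph{blocks}. The blocks partition the columns of the row into intervals, with the rightmost interval on top. A block holds its two end columns, a number $a$, and a pointer to an array $w$, such that the entry in each of its columns $j$ is $a + w_j$. Initially each row is one block, with $a = 0$ and $w$ the row itself.

To \emph{trim} a row to column $j$, we pop the blocks that lie entirely to the right of $j$ and shorten the top block so that it ends at $j$. This takes constant time plus the number of pops. The last entry of a row can be read in constant time, and an entire row in $O(N)$ time.

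A gluing proceeds in three steps, starting from a table with indices $\ell - 1, \dots, r + 1$.

First, we add the current $\sigma$ and the column $D(\cdot,\ell-1)$ to the record. This column is the first row of the transposed half. In both halves we then discard rows $\ell - 1$ and $r + 1$ and trim the other rows to column $r$.

Second, we read row $\ell$ and the last entries of all rows, in both halves. This gives rows $\ell$ and $r$ and columns $\ell$ and $r$ of $D$. From them we compute $\sigma'$, and new arrays $a$ and $w$ for each half.

Third, we update each half. By Lemma~\ref{lem:stair}, the improved entries of row $i$ are those to the right of some column $z_i \geq i$, and $z_\ell \leq \dots \leq z_r = r$. We go over the rows $i = r-1, \dots, \ell$. In row $i$ we set $j = z_{i+1}$ and trim the row to $j$, which discards only improved entries. As long as the last entry $(i,j)$ is improved, we decrease $j$ by one and trim again. We stop at $j = z_i$. If $z_i < r$, we push one block with columns $z_i + 1, \dots, r$, the number $a_i$, and a pointer to the new array $w$. The row now represents $D'$.

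The index $j$ never increases during the third step. So, apart from the pops, a gluing takes $O(N)$ time, and it pushes $O(N)$ blocks. Each block is popped at most once, and a run has at most $N/2$ gluings. At the end of the run we write out the table explicitly. The total time and space are $O(N^2)$. The record has size $O(N^2)$, and by Lemma~\ref{lem:describe} it lets us lift a profile through each gluing in $O(N)$ time. This proves Lemma~\ref{lem:table}.

\section{Building the dual graph from cheap ears} \label{sec:ears}

In this section we prove Lemma~\ref{lem:ears}. The difficulty is that $K$ must stay connected, while a small separator of a region may be far from its boundary. A path that reaches such a separator is too long to be one ear. We divide the path into segments by short cycles, so that each segment is charged only for the perimeter of a small region.

\begin{lemma} \label{lem:split}
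    Let $R$ be an unfinished region whose triangles have nonnegative weights. In $O(n_R)$ time we can find a sequence of ears in $R$, of total cost $O(n_R + |\partial R|^2)$, such that the regions $R'$ into which they divide $R$ satisfy the following.
    \begin{enumerate}[label=(\alph*),nolistsep]
        \item Every unfinished $R'$ has at most half of the weight of $R$.
        \item $\sum_{R'} \gamma(R')^2 = O(n_R)$, where $\gamma(R')$ is the number of steps of the boundary walk of $R'$ that run along new edges.
    \end{enumerate}
\end{lemma}
\begin{proof}
    The \emph{level} of a vertex of $H$ inside $R$ is its distance from $K$. All other vertices have level $0$. The levels of adjacent vertices differ by at most one, and so do the levels of the corners of a triangle. For every $i \geq 1$, the vertices of level less than $i$ induce a connected subgraph of $H$, since $K$ is connected and each of them reaches $K$ through such vertices. Let $B$ be a breadth-first forest, which connects every vertex inside $R$ to a parent whose level is smaller by one.

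    \medskip\noindent\emph{Three paths.}
    Adding $B$ to $K$ does not split $R$. Hence the other edges inside $R$, viewed as edges of $G$, connect the triangles of $R$. If we go on to add these edges one by one, each splits a region, so there are $n_R - 1$ of them and they form a tree $Y$. Choose a triangle $\tau$ such that every component of $Y - \tau$ has at most half of the weight. Let $L_1, L_2, L_3$ be the paths in $B$ from the corners of $\tau$ to $K$. They may be trivial or coincide, and once two of them meet they continue together. Let $h$ be the smallest level of a corner of $\tau$. Each path has $h$ or $h+1$ edges.

    The ears that we add will contain the three paths and all sides of $\tau$ that are not in $K$. This ensures (a). Indeed, if we add to $K$ all of $B$ and the sides of $\tau$, then $R$ is divided into the finished region $\tau$ and the components of $Y - \tau$. The edges of $B$ outside the three paths can then be deleted leaf by leaf, which merges no regions. Adding further edges only refines the division.

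    \medskip\noindent\emph{Short cycles.}
    For $1 \leq i \leq h$, let $O_i$ be the set of triangles of $H$ that have a corner of level less than $i$. This set is nonempty and connected in $G$, because those corners induce a connected subgraph of $H$. Let $Z_i$ be the component of $G - O_i$ that contains $\tau$. Every other component of $G - O_i$ is adjacent to $O_i$, so the complement of $Z_i$ is connected. Hence the edges that leave $Z_i$ form a simple cycle $C_i$ of $H$.

    An edge of $C_i$ borders a triangle of $Z_i$ and a triangle of $O_i$, so both of its ends have level exactly $i$. The cycles are therefore disjoint and lie inside $R$, and $\sum_i |C_i| = O(n_R)$. Each of $L_1, L_2, L_3$ leads from a corner of $\tau$ to a vertex of level $0$, which is not a corner of any triangle of $Z_i$. So it meets $C_i$, necessarily in its unique vertex of level $i$. Since $Z_h \subseteq \dots \subseteq Z_1$, one search in $G$ from $\tau$, resumed from the edges of $C_{i+1}$ to obtain $Z_i$, finds all the cycles in $O(n_R)$ time.

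    We select some of the cycles greedily. Let $i_0 = 0$. Given $i_{j-1}$, let $i_j$ be the smallest $i$ with $i_{j-1} < i \leq h$ and $|C_i| \leq i - i_{j-1}$. If there is no such $i$, we set $q = j$ and $i_q = h + 1$, and stop. Put $g_j = i_j - i_{j-1}$, so that $|C_{i_j}| \leq g_j$ for $j < q$. Every level $i$ strictly between $i_{j-1}$ and $i_j$ has $|C_i| > i - i_{j-1}$, so the cycles of these levels have total length at least $g_j(g_j - 1)/2$. Also $\sum_j g_j = h + 1 \leq \sum_i |C_i| + 1$. Consequently
    \begin{equation} \label{eq:gaps}
        \sum_{j=1}^{q} g_j^2 \leq 3 \sum_{i=1}^{h} |C_i| + 1 = O(n_R) .
    \end{equation}

    \medskip\noindent\emph{The ears.}
    We add ears in $q$ stages. In stage $j < q$ we first add the segment of $L_1$ between levels $i_{j-1}$ and $i_j$. It starts on $K$ or on $C_{i_{j-1}}$, and is a pendant ear. We then add the cycle $C_{i_j}$, which has exactly one vertex in the current graph. Last, we add the missing parts of the segments of $L_2$ and of $L_3$ between the same levels. Each nonempty missing part is an ear, since paths that have met stay together. In stage $q$ we add the remaining parts of the three paths, and then the missing sides of $\tau$ one at a time. Stage $j$ has at most six ears, with at most $6 g_j$ edges in total.

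    Let $R_1 = R$, and for $j < q$ let $R_{j+1}$ be the open disc bounded by $C_{i_j}$ that contains $\tau$. It consists of the triangles of $Z_{i_j}$. At the end of stage $j$, every edge of the current graph outside $C_{i_j}$ has an end of level less than $i_j$, and so does not lie in $R_{j+1}$. Thus $R_{j+1}$ is a region at that time, with perimeter at most $g_j$. All later ears lie in $R_{j+1}$: each is a side of $\tau$, or is connected to a corner of $\tau$ through vertices of level greater than $i_j$.

    It follows that the ears of stage $j$ lie in $R_j$. Their cost is $O(|\partial R|^2 + g_1^2)$ for $j = 1$, and $O(g_{j-1}^2 + g_j^2)$ for $j > 1$. By \eqref{eq:gaps} the total cost is $O(n_R + |\partial R|^2)$. Finally, set $g_0 = 0$ and $R_{q+1} = \emptyset$. For the final regions that lie in $R_j$ but not in $R_{j+1}$, the values of $\gamma$ add up to at most $g_{j-1} + 12 g_j$. So \eqref{eq:gaps} also gives (b).
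\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:ears}]
    We start with a single vertex of $H$. In each round we apply Lemma~\ref{lem:split} to every unfinished region. In odd rounds every triangle has weight $1$. In even rounds the weight of a triangle is the number of its sides in $K$, so that the weight of a region is its perimeter. A round takes $O(n)$ time, and every edge of $H$ is stored in one ear only, so the space is $O(n)$. Property (ii) follows from (a) in the odd rounds. It implies that all regions are finished, that is $K = H$, after $O(\log n)$ rounds.

    Let $\Phi_j$ be the sum of the squared perimeters of the unfinished regions after round $j$. Suppose that a round divides $R$ into regions $R'$, and write $|\partial R'| = \alpha(R') + \gamma(R')$, where $\alpha(R')$ counts the steps inherited from the boundary walk of $R$. The values of $\alpha$ add up to $|\partial R|$, so $\sum \alpha(R')^2 \leq |\partial R|^2$. In an even round, (a) gives $\alpha(R') \leq |\partial R|/2$ for every unfinished $R'$, so the sum over these regions is at most $|\partial R|^2/2$. Using (b) and $(\alpha + \gamma)^2 \leq \frac{5}{4}\alpha^2 + 5\gamma^2$, we get
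    \[
        \Phi_{2k+1} \leq \tfrac{5}{4} \Phi_{2k} + O(n), \qquad
        \Phi_{2k+2} \leq \tfrac{5}{8} \Phi_{2k+1} + O(n) \leq \tfrac{25}{32} \Phi_{2k} + O(n) .
    \]
    Since $\Phi_0 = 0$, we have $\Phi_j = O(n)$ for all $j$. Finished regions have perimeter at most $3$, and the cost of round $j$ is $O(n + \Phi_{j-1})$. This proves (i).

    For (iii), apply the same inequalities to the regions inside $R$ only. After $2k$ further rounds their squared perimeters sum to at most $(25/32)^k |\partial R|^2 + O(n_R)$. Summing the costs over the $O(\log n)$ remaining rounds gives $O(n_R \log n + |\partial R|^2)$.
\end{proof}

We note that our algorithm spends linear time in each round, and the logarithmic factor is just the number of rounds. We do not know whether this factor is necessary. Any $o(n \log n)$ time algorithm would also improve the bound of Borradaile and Klein \cite{BK09} for a single source and a single sink.

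\end{document}
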